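# The chromatic numbers of high-dimensional spaces and spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\chi(\mathbb R^d)\ge 2.447^d$ for large $d$. The best previous bounds were $(2+o(1))^d\le\chi(\mathbb R^d)\le(2.598\ldots+o(1))^d$. We also prove $\chi(\mathbb R^d)\ge(3-o(1))^d/\tau_d$, where $\tau_d$ is the kissing number. So the known upper bound has the right base unless kissing numbers are exponentially larger than their classical lower bound. For spheres of radius $1/2<R\le\sqrt3/2$ we determine the base unconditionally: the chromatic number is $(2R+o(1))^d$. This extends the double-cap theorem, on the exponential scale, to every angle at which a cap is optimal on that scale, and to non-measurable colourings.

## 1. Introduction

For $X\subset\mathbb R^d$, let $\chi(X)$ be the least number of colours needed to colour $X$ with no two points at distance 1 coloured alike. Let $m_1(\mathbb R^d)$ be the supremum of the upper densities of measurable sets avoiding distance 1. Let $\alpha_d(\theta)$ be the supremum of the normalized measures of subsets of $S^{d-1}$ with no two points at angle $\theta$. On the sphere $S^{d-1}_R$ of radius $R$, distance 1 corresponds to $\sin(\theta/2)=1/(2R)$.

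### Previous results

Erdős asked for the limit of $\chi(\mathbb R^d)^{1/d}$. Frankl and Wilson [FW] proved exponential growth. Until 2026 the best bases were $1.239$ from below (Raigorodskii [Ra]) and $3$ from above (Larman and Rogers [LR]). Davies [D1] recently proved
$$(2+o(1))^d\le 1/m_1(\mathbb R^d)\le\chi(\mathbb R^d)\le\big(\tfrac{3\sqrt3}{2}+o(1)\big)^d,\tag{1}$$
and conjectured that one of these two bases is tight. See also [D2], which credits Hoffman with the upper base.

On the sphere, Ibiapina, Gomes, Pio, Belo and Ferreira [I] proved the double-cap conjecture, which gives $\alpha_d(\pi/2)=(1/\sqrt2+o(1))^d$. They left open the growth rate of the corresponding unrestricted chromatic number.

Coverings by caps [Ro] give $\chi(S_R^{d-1})\le(2R+o(1))^d$. For $R>\sqrt3/2$, Bikeev, Voronov and Raigorodskii [BVR] used measurable colourings to obtain the exponentially smaller bound
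$$\chi(S^{d-1}_R)\le\Big(\tfrac{3\sqrt3}{2}\big(1-\tfrac1{4R^2}\big)+o(1)\Big)^d.\tag{2}$$

### New results

Let $M_d(\varphi)$ be the largest number of points of $S^{d-1}$ with pairwise angles at least $\varphi$. The kissing number is $\tau_d=M_d(\pi/3)$.

**Theorem 1.** *Fix $0<\varphi\le\pi/2$. Both $\chi(\mathbb R^d)$ and $1/m_1(\mathbb R^d)$ are at least*
$$\frac{\big(1+1/\sin(\varphi/2)-o(1)\big)^d}{M_d(\varphi)}.$$
*In particular, both are at least $2.447^d$ for large $d$, and both are at least $(3-o(1))^d/\tau_d$.*

This rules out the base 2 in (1). The Chabauty–Shannon–Wyner bound is $\tau_d\ge(2/\sqrt3-o(1))^d$, and no exponential improvement of it is known. If it is tight, Theorem 1 and (1) give $\chi(\mathbb R^d)^{1/d}\to3\sqrt3/2$. We do not determine this limit unconditionally. For spheres in the following range we do.

**Theorem 2.** *For fixed $1/2<R\le\sqrt3/2$ and fixed $\arccos\frac13\le\theta<\pi$,*
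$$\chi(S_R^{d-1})=(2R+o(1))^d,\qquad \alpha_d(\theta)=\big(\sin(\theta/2)+o(1)\big)^d.$$

By (2), neither formula holds for any larger radius or smaller angle. The case $R=1/\sqrt2$ answers the question left open in [I]. It also improves the lower bound $(1.37+o(1))^{\sqrt D}$ of [AKKR] for Borsuk's problem.

**Corollary.** *Some finite subset of $\mathbb R^D$ cannot be partitioned into fewer than $(2^{1/\sqrt2}-o(1))^{\sqrt D}$ parts of smaller diameter. Here $2^{1/\sqrt2}=1.632\ldots$*

These results follow from a measure bound and a transfer theorem. Put
$$G(a,y)=\sqrt{1-a^2y^2}+y\sqrt{1-a^2}=\frac{\sin(\arcsin a+\arcsin ay)}{a}.$$

**Theorem 3.** *Fix $0<\theta<\pi$ and let $a=\sin(\theta/2)$.*

*(a) If $\cos\theta\le1/3$, then $\alpha_d(\theta)\le(a+o(1))^d$.*

*(b) If $\cos\theta>1/3$, and $\varphi\le\pi/2$ is fixed with $y=1/\sin(\varphi/2)\in[\sqrt2,\cot(\theta/2)]$, then*
$$\alpha_d(\theta)\le M_d(\varphi)\,\big(G(a,y)-o(1)\big)^{-d}.$$

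Join two points of $S^{d-1}$ when they are at angle $\theta$. Let $\bar\alpha_d(\theta)$ be the infimum of the independence ratios of the finite subgraphs of this graph.

**Theorem 4.** *For $d\ge100$ and $0<\theta<\pi$, we have $\bar\alpha_{d+1}(\theta)\le\alpha_d(\theta)$.*

### Method

Suppose first that a set in $\mathbb R^d$ consists of blocks of diameter less than 1, at mutual distances greater than 1. By the Brunn–Minkowski and isodiametric inequalities, passing to the $r$-neighbourhood multiplies the volume of each block by at least $(1+2r)^d$; compare [KMOR]. As in Blichfeldt's packing argument, spherical codes bound the overlap of these neighbourhoods. This gives the density bound of Theorem 1 for such sets.

A general set need not have blocks, because being closer than 1 is not a transitive relation. We replace the set by the barycentres of suitable measures on it. A modified Voronoi decomposition shows that their neighbourhoods grow at least as fast as those of blocks (Sections 3 and 4). We then show that either they grow substantially faster, or actual blocks appear (Section 5).

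Theorem 4 is a spherical counterpart of the Euclidean transfer theorem in [D1]. We prove it by the circle method (Section 6). The use of highly divisible distances there is borrowed from work on distance sets in $\mathbb Z^d$ [Mag].

## 2. Three lemmas

Throughout, $t=\cos\theta$. Let $S=S^{d-1}$ carry the uniform probability measure $\sigma$, and let $B$ be the closed unit ball.

Let $v(r)$ be the measure of a cap of angular radius $r$. The function $v$ is log-concave. For fixed $r$, we have $v(r)^{1/d}\to\sin r$ if $0<r\le\pi/2$, and $v(r)\to1$ if $r>\pi/2$.

For $p,q\in B$ put $\angle(p,q)=\arccos(p\cdot q)$, **without normalizing** $p$ and $q$. This satisfies the triangle inequality, since any three points of $B$ can be completed to unit vectors by mutually orthogonal extra components. For $K\subset B$ define
$$K^r=\{z\in S:\angle(z,p)<r\text{ for some }p\in K\}.$$
These sets are open, and $(K^r)^h\subset K^{r+h}$. The spherical isoperimetric inequality says that, for Borel $E\subset S$ and $h>0$,
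$$\sigma(E)=v(\beta)>0\quad\Longrightarrow\quad\sigma(E^h)\ge v(\beta+h).\tag{3}$$

**Lemma 5.** *(a) If $E\subset S$ is Borel and $\sigma(E)\le v(\beta)$, then $\sigma(E^h)\ge\frac{v(\beta+h)}{v(\beta)}\sigma(E)$.*

*(b) If $p\cdot p'>\cos\theta$ for all $p,p'\in K$, including $p=p'$, then $\sigma(K^r)\le v(\theta/2+r)$ for $r\le\pi/2-\theta/2$.*

*Proof.* Part (a) follows from (3) and log-concavity. In (b), the triangle inequality shows that $K^{\pi/2-\theta/2}$ contains no antipodal pair. Its measure is therefore at most $v(\pi/2)$. Now apply (3) to $K^r$. ∎

The next lemma is an elementary form of Eldan's stochastic localization [E]. Norms of matrices are operator norms.

**Lemma 6.** *Let $\gamma>0$ and $C(\gamma)=2^{4/\gamma^2}$. For every probability measure $\mu$ on $B$ there is a probability measure $\mu'\le C(\gamma)\mu$ with $\|\operatorname{Cov}\mu'\|\le\gamma$.*

*Proof.* Let $m$ be the mean of $\mu$. Suppose its covariance has a unit eigenvector $u$ with eigenvalue $\lambda>\gamma$, and choose the sign so that $m\cdot u\ge0$. Multiply $\mu$ by the probability density $1+\frac12(x-m)\cdot u$, which takes values in $[0,2]$. The new mean is $m+\lambda u/2$, so its squared length has increased by more than $\gamma^2/4$. This step can be repeated at most $4/\gamma^2$ times. ∎

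The third lemma is a statement of Frankl–Rödl type [FR].

**Lemma 7.** *Let $L\ge1$, let $\varepsilon=1/(40L^3)$, and let $d$ be large. Let $A\subset S$ be compact and avoid the angle $\theta$. If $X,Y$ are independent random points of $A$ with densities at most $L^d$ with respect to $\sigma$, then*
$$\Pr(|X\cdot Y-t|\le2\varepsilon)<1/2.$$

*Proof.* Put $\nu=d/2-1$. By the Funk–Hecke formula, for $\lambda>0$ the kernel $e^{i\lambda x\cdot y}$ acts on spherical harmonics of degree $l$ as multiplication by
$$i^l\,\Gamma(\nu+1)(2/\lambda)^\nu J_{\nu+l}(\lambda).$$
The Bessel functions here are bounded by 1, and each density has $L^2$ norm at most $L^{d/2}$. Using $\Gamma(\nu+1)\le\nu^\nu$ and $d\le3\nu$, we get
$$|\mathbb E e^{i\lambda X\cdot Y}|\le\min\{1,(\Lambda/|\lambda|)^\nu\},\qquad\Lambda=dL^3.\tag{4}$$

Let $k=\lceil d/3\rceil$, so that $k\le\nu-1$. By Fourier inversion, $X\cdot Y$ has a $C^{k-1}$ density whose $(k-1)$st derivative is bounded by
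$$\frac{\Lambda^k}{\pi}\Big(\frac1k+\frac1{\nu-k}\Big)\le\Lambda^k.$$
Since $A$ is compact, this density vanishes on a neighbourhood of $t$. Taylor's theorem at $t$ now bounds the probability by
$$\frac{2(2\varepsilon\Lambda)^k}{k!}\le2(6e\varepsilon L^3)^k<2^{1-k}.\qquad∎$$

## 3. A decomposition of angle-avoiding sets

The constants in the following proposition do not depend on the dimension.

**Proposition 8.** *Fix $0<\delta<1/10$. There are $\varepsilon,h_0>0$ and an integer $N$ with the following property for large $d$. Let $A\subset S$ be compact and avoid the angle $\theta$, with $\sigma(A)\ge3^{-d}$. Then there are a set $P\subset B$, a partition of $P$ into finitely many classes $K$, and a Borel partition $(V_K)$ of $S$ indexed by these classes, such that:*

*(i) $\sigma(P^\delta)\ge\sigma(A)/2$.*

*(ii) For any classes $K,K'$, possibly equal, either $p\cdot p'>t+\varepsilon$ on all of $K\times K'$, or $p\cdot p'<t-\varepsilon$ on all of $K\times K'$.*

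*(iii) $P^r\cap V_K\subset K^{r+\delta}$ for $0<r\le\pi/2$.*

*(iv) Every point of $S$ lies in fewer than $N$ of the sets $(V_K)^{h_0}$.*

In the first case of (ii) we call $K$ and $K'$ *near*.

*Proof.* Set
$$L=\frac7{\sin(\delta/6)},\qquad\varepsilon=\frac1{40L^3},\qquad\gamma=\frac{\varepsilon^2}8.$$
Call a probability measure $\mu$ on $A$, with mean $p$, a *cloud* if
$$\mu\le L^d\sigma\qquad\text{and}\qquad\|\operatorname{Cov}\mu\|\le\gamma(2-|p|^2).$$
Let $P$ be the set of means of clouds.

*Proof of (i).* Cover $S$ by at most $1/v(\delta/6)$ caps of radius $\delta/3$. The caps $C$ with $\sigma(A\cap C)\ge\frac12\sigma(A)v(\delta/6)$ cover at least half of $A$. For such a cap and large $d$, the uniform measure on $A\cap C$ has density at most $(L/2)^d$.

Once $2^d\ge C(\gamma)$, Lemma 6 turns this measure into a cloud supported in $C$. Its mean $p$ satisfies $x\cdot p\ge\cos(2\delta/3)$ for every $x\in C$. Hence $C\subset P^\delta$.

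*Proof of (ii).* Draw $X,Y$ independently from clouds with means $p,p'$. Conditioning on $Y$ gives
$$\operatorname{Var}(X\cdot Y)\le\|\operatorname{Cov}X\|+\|\operatorname{Cov}Y\|\le4\gamma=\varepsilon^2/2.$$
So $|X\cdot Y-p\cdot p'|\le\varepsilon$ with probability at least $1/2$. By Lemma 7,
$$|p\cdot p'-t|>\varepsilon\qquad\text{for all }p,p'\in P.\tag{5}$$

Put $p$ and $p'$ in the same class if
$$\{q\in P:p\cdot q>t\}=\{q\in P:p'\cdot q>t\}.$$
Then (ii) holds. By (5), points of different classes are at Euclidean distance greater than $2\varepsilon$. In particular there are finitely many classes.

*An averaging property.* Let $N=\lceil2C(\gamma\varepsilon^2)\rceil$. We claim that any $p_1,\dots,p_N$ from distinct classes have a convex combination $p=\sum w_ip_i$ such that
$$p\in P\qquad\text{and}\qquad|p|^2\le\sum_i w_i|p_i|^2-\varepsilon^2.\tag{6}$$

Apply Lemma 6 to the uniform measure on the $p_i$. It gives weights $w_i\le1/2$ for which the covariance of the $p_i$ has norm at most $\gamma\varepsilon^2$. Then
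$$\sum_iw_i|p_i|^2-|p|^2=\frac12\sum_{i,j}w_iw_j|p_i-p_j|^2\ge2\varepsilon^2\Big(1-\sum_iw_i^2\Big)\ge\varepsilon^2.$$
Choose clouds $\mu_i$ with means $p_i$. The mixture $\sum w_i\mu_i$ has mean $p$ and density at most $L^d$. Its covariance has norm at most
$$\gamma\Big(2-\sum_iw_i|p_i|^2\Big)+\gamma\varepsilon^2\le\gamma(2-|p|^2).$$
It is therefore a cloud, which proves (6).

*The cells.* Let $\kappa=1-\cos\delta$ and $h_0=\kappa\varepsilon^2/2$. Define 1-Lipschitz functions on $S$ by
$$s_K(z)=\sup_{p\in K}\big(z\cdot p-\kappa|p|^2\big),\qquad s(z)=\max_Ks_K(z).$$
Order the classes, and put $z$ in $V_K$ for the first $K$ with $s_K(z)=s(z)$.

*Proof of (iii).* If $z\in P^r\cap V_K$, then $s_K(z)=s(z)>\cos r-\kappa\ge\cos(r+\delta)$. Hence $z\cdot p>\cos(r+\delta)$ for some $p\in K$.

*Proof of (iv).* If $z\in(V_K)^{h_0}$, then $s_K(z)>s(z)-2h_0$. Suppose this holds for $N$ classes. Choose a point $p_i$ in each of them with
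$$z\cdot p_i-\kappa|p_i|^2>s(z)-\kappa\varepsilon^2.$$
The point $p\in P$ given by (6) then satisfies $z\cdot p-\kappa|p|^2>s(z)$. This contradicts the definition of $s$. ∎

## 4. Growth of neighbourhoods, and Theorem 3(a)

Define
$$\psi=\begin{cases}\pi/2-\theta/2,&t\le1/3,\\ \arccos\sqrt t,&t>1/3.\end{cases}$$
Since $\sin^2(\theta/2)=(1-t)/2$, in both cases
$$\cos^2\psi\ge t\qquad\text{and}\qquad\theta/2+\psi\le\pi/2.$$

Let $A$ be a compact set avoiding $\theta$, with $\sigma(A)\ge3^{-d}$. Fix $0<\delta<\min(\psi/3,1/10)$ and apply Proposition 8. Choose $h\le h_0$ and an integer $J$, both independent of $d$, so that the radii $r_j=\delta+jh$ end at $r_J=\psi-\delta$.

Suppose that $j\le J$ and that the piece $P^{r_j}\cap V_K$ is nonempty. By (iii), some $p\in K$ has $|p|>\cos\psi$, so $p\cdot p>t$. By (ii), **$K$ is near itself**. Lemma 5(b) and (iii) then give
$$\sigma(P^{r_j}\cap V_K)\le v(\theta/2+\delta+r_j).$$

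The $h$-neighbourhoods of these pieces lie in $P^{r_{j+1}}$, and by (iv) they cover each point fewer than $N$ times. Summing Lemma 5(a) over the pieces gives
$$N\sigma(P^{r_{j+1}})\ge\frac{v(\theta/2+\delta+r_{j+1})}{v(\theta/2+\delta+r_j)}\,\sigma(P^{r_j}).\tag{7}$$
These ratios telescope. With (i), we obtain
$$\sigma(P^{r_j})\ge\frac{\sigma(A)}{2N^J}\cdot\frac{v(\theta/2+\delta+r_j)}{v(\theta/2+2\delta)}\qquad(0\le j\le J).\tag{8}$$

If $t\le1/3$, then $\theta/2+\delta+r_J=\pi/2$, and (8) gives
$$\sigma(A)\le4N^Jv(\theta/2+2\delta).$$
Restricting to compact sets loses nothing, by inner regularity. Sets of measure less than $3^{-d}$ satisfy the desired bound anyway, since $a\ge1/\sqrt3$. Take $d$th roots, let $d\to\infty$, and then let $\delta\to0$. This proves Theorem 3(a). ∎

## 5. Finding blocks, and Theorem 3(b)

Now let $1/3<t<1$, and keep the notation of Section 4. Then $\sin\psi=\sqrt2\,a$. Define $\omega\in(0,\theta/2)$ by
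$$\sin^2\omega=\frac{(1-t)(1+2t)}{3+5t}.$$
Call a class $K$ *thick* if $\sigma(K^{\pi/2-\omega})>2/3$, and *thin* otherwise.

**Lemma 9.** *Nearness is transitive on thick classes.*

*Proof.* Let $K_0,K_1,K_2$ be thick, with $K_0$ near both $K_1$ and $K_2$. Write $s=\sin\omega$. Three sets of measure greater than $2/3$ have a common point. So there are $z\in S$ and $p_i\in K_i$ with
$$z\cdot p_0<-s,\qquad z\cdot p_1>s,\qquad z\cdot p_2>s.$$

Put $u=s(1+t)z+(t+s^2)p_0$ and $Q=s^2(1+2t)+t^2$. For $i=1,2$ we have $p_0\cdot p_i>t$, and expanding gives
$$u\cdot p_i>Q,\qquad|u|^2\le(1-s^2)Q.$$
Our choice of $\omega$ gives $Q=(1+t)^3/(3+5t)$ and $1-s^2=2(1+t)^2/(3+5t)$. Therefore
$$\frac u{|u|}\cdot p_i>\sqrt{\frac{1+t}2}=\cos\frac\theta2\qquad(i=1,2).$$
The triangle inequality yields $p_1\cdot p_2>t$. By (ii), $K_1$ is near $K_2$. ∎

We distinguish two cases.

### Case 1: for every $j<J$, the cells of thin classes contain at least half of $P^{r_j}$

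For large $d$ we have $v(\pi/2+\delta)>2/3$. Since $\psi<\pi/2-\omega$, inequality (3) shows that every thin class satisfies
$$\sigma(K^r)\le v(\omega+r+\delta)\qquad(r\le\psi).$$
So its piece $P^{r_j}\cap V_K$ has measure at most $v(\omega+2\delta+r_j)$. Repeat the argument for (7) using only the thin pieces, which costs a factor 2 at each step. Telescoping gives
$$\sigma(A)\le2(2N)^J\,\frac{v(\omega+3\delta)}{v(\omega+\psi)}.\tag{9}$$

### Case 2: for some $j<J$, the cells of thick classes contain at least half of $P^{r_j}$

Put $r=r_j+\delta<\psi$. Let $W$ be the union of the thick classes that are near themselves. By (iii) and Section 4,
$$\sigma(W^r)\ge\tfrac12\sigma(P^{r_j}).$$
By Lemma 9, the relation $p\cdot p'>t$ is an equivalence relation on $W$.

We next move its equivalence classes onto the sphere. Every $p\in W$ has $|p|^2>t+\varepsilon$. Split $W$ into the at most $1/\varepsilon$ shells
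$$W_b=\{p\in W:b-\varepsilon<|p|^2\le b\},\qquad b\in\{1,1-\varepsilon,\dots\},\quad b>t+\varepsilon.$$
Choose $b$ with $\sigma(W_b^r)\ge\varepsilon\sigma(W^r)$. Let $U_1,\dots,U_m\subset S$ be the images of the equivalence classes of $W_b$ under $p\mapsto p/|p|$. Define $\theta'$ by $\cos\theta'=t/b$, and put $a'=\sin(\theta'/2)\le a$.

For equivalent $p,p'\in W_b$, we have $p\cdot p'>t\ge(t/b)|p||p'|$. For inequivalent ones,
$$p\cdot p'<t-\varepsilon\le(t/b)(b-\varepsilon)\le(t/b)|p||p'|.$$
Thus the $U_i$ are blocks: angles within a block are less than $\theta'$, and angles between different blocks exceed $\theta'$.

Let $y_0=(\sin r)/a$, so that $y_0<\sqrt2\le y$. Define acute angles $r'<\rho$ by
$$\sin r'=a'y_0,\qquad\sin\rho=a'y.$$
Since $y\le\cot(\theta/2)\le\cot(\theta'/2)$, we have $\theta'/2+\rho\le\pi/2$.

Because $\cos^2r\ge t$ and $t<b\le1$,
$$1-\frac{\cos^2r}{b}=2a'^2\,\frac{b-\cos^2r}{b-t}\le2a'^2\,\frac{1-\cos^2r}{1-t}=\sin^2r'.$$
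So $(\cos r)/\sqrt b\ge\cos r'$, and hence $W_b^r\subset\bigcup_iU_i^{r'}$. Applying both parts of Lemma 5 to each block, with $\theta'$ in place of $\theta$, gives
$$\sum_i\sigma(U_i^\rho)\ge\frac{v(\theta'/2+\rho)}{v(\theta'/2+r')}\cdot\frac\varepsilon2\,\sigma(P^{r_j}).\tag{10}$$

The left side is at most $M_{d+1}(\varphi)$. To see this, fix $z\in S$. For each $i$ with $z\in U_i^\rho$, pick $x_i\in U_i$ within angle $\rho$ of $z$. These points lie in the Euclidean ball of radius $\sin\rho=a'y$ about $(\cos\rho)z$, and their mutual distances exceed $2a'$. Lift them vertically to the hemisphere over that ball in $\mathbb R^{d+1}$. Distances do not decrease, so the lifted points have pairwise angles at least $2\arcsin(1/y)=\varphi$. Thus $z$ lies in at most $M_{d+1}(\varphi)$ of the sets $U_i^\rho$.

The $d$th root of the ratio of cap measures in (10) tends to $G(a',y)/G(a',y_0)$. The convergence is uniform in $A$, because $(j,b)$ ranges over a finite set independent of $d$. Moreover,
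$$\frac{\partial}{\partial a}\log G(a,y)=-\frac{ay}{\sqrt{1-a^2}\sqrt{1-a^2y^2}}$$
is decreasing in $y$. Since $a'\le a$, it follows that
$$\frac{G(a',y)}{G(a',y_0)}\ge\frac{G(a,y)}{G(a,y_0)}=\frac{aG(a,y)}{\sin(\theta/2+r)}.$$
Combining this with (8) and (10), we obtain
$$\sigma(A)\le M_{d+1}(\varphi)\left(\frac{\sin(\theta/2+2\delta)}{aG(a,y)}+o(1)\right)^d.\tag{11}$$

### Comparing the two cases

Put
$$T=\frac{\sin(\omega+\psi)}{\sin\omega}=\sqrt t+(1+t)\sqrt{\frac2{1+2t}}.$$
A greedy choice of points gives $M_{d+1}(\varphi)\ge1/v(\varphi)=(\sin\varphi+o(1))^{-d}$. Combine (9), (11) and the trivial case $\sigma(A)<3^{-d}$, and let $\delta\to0$. This gives
$$\limsup_{d\to\infty}\left(\frac{\alpha_d(\theta)}{M_{d+1}(\varphi)}\right)^{1/d}\le\max\left\{\frac{\sin\varphi}3,\ \frac{\sin\varphi}T,\ \frac1{G(a,y)}\right\}.\tag{12}$$

We show that the last term is the largest. Write $y^{-2}=a^2+(1-a^2)x^2$ with $0\le x\le1$. Then
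$$G(a,y)\sin\varphi=(1+t)(1+x)\sqrt{1-x^2}\le\tfrac{3\sqrt3}4(1+t)<3,\tag{13}$$
with equality in the middle at $x=1/2$.

On the other hand,
$$\frac T{1+t}=\frac{\sqrt t}{1+t}+\sqrt{\frac2{1+2t}}.$$
The first summand increases on $[1/3,1]$ and the second decreases. So the sum exceeds $0.43+0.89$ on $[1/3,3/4]$, and it exceeds $0.49+0.81$ on $[3/4,1]$. In both ranges it exceeds $1.3>3\sqrt3/4$.

Hence the maximum in (12) is $1/G(a,y)$. Finally, $\alpha_{d+1}(\theta)\le\alpha_d(\theta)$ by averaging over great subspheres. Theorem 3(b) follows. ∎

## 6. Finite graphs: proof of Theorem 4

In this section $d\ge100$ is fixed, and implied constants may depend on $d$. Write $e(x)=e^{2\pi ix}$.

For $j\to\infty$, let $n=1+(j!)^2$, and let $k$ be the largest integer with $k\le tn$ and $k\equiv1\pmod{j!}$. Then $k/n\to t$. Put
$$\Omega=\{x\in\mathbb Z^d:|x|^2=n\},$$
and let $X,X',Y$ be independent uniform points of $\Omega$.

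Choose $c\in(0,1]$ with $c(1-k/n)=1-t$. The map $x\mapsto(x\sqrt{c/n},\sqrt{1-c})$ embeds $\Omega$ in $S^d$ and sends inner product $k$ to inner product $t$. Hence there is a set $A_j\subset\Omega$ of relative size at least $\bar\alpha:=\bar\alpha_{d+1}(\theta)$ in which no inner product equals $k$. From these sets we shall construct a measurable subset of $S$ that avoids $\theta$ and has measure at least $\bar\alpha$.

Below, $Q$ and $Q_0$ denote factorials that are at least $24$. Put
$$\Omega_Q=\{u\in(\mathbb Z/Q)^d:|u|^2\equiv1\pmod{2Q}\},$$
which is well defined since $Q$ is even. We use two classical results on sums of squares; see Malyshev [Mal].

* For fixed $m\ge5$, the number of representations of $n\ge1$ as a sum of $m$ squares is $\asymp n^{m/2-1}$.
* For fixed $Q$, as $n\to\infty$ with $n\equiv1\pmod{2Q}$, the law of $(X\bmod Q,\ X/\sqrt n)$ converges to the uniform measure on $\Omega_Q\times S$. (The local densities of the classes in $\Omega_Q$ are equal, by Hensel's lemma.)

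### An exponential sum

Dissect $\mathbb R/\mathbb Z$ into the Farey arcs of order $\lfloor\sqrt n\rfloor$. Each point is then written as $\xi=\ell/q+\beta$, with $(\ell,q)=1$, $q\le\sqrt n$ and $|\beta|\le1/(q\sqrt n)$. The arc about $\ell/q$ contains all points with $|\beta|<1/(2q\sqrt n)$. Set $H(\xi)=q(1+n|\beta|)$.

**Lemma 10.** *The function $F(\xi)=\mathbb E\,1_{A_j}(X)1_{A_j}(Y)\,e(\xi X\cdot Y)$ satisfies $|F(\xi)|\ll H(\xi)^{-3}$.*

*Proof.* Let
$$\Theta(\eta,\zeta)=n^{-1/2}\sum_{y\in\mathbb Z}e^{-\pi y^2/n}\,e(\eta y^2+\zeta y),$$
and let $\Theta_0$ be the same sum restricted to $|y|\le\sqrt n$. We need two standard estimates, both uniform in $\eta,\zeta$:
$$|\Theta(\eta,\zeta)|\ll H(\eta)^{-1/2},\qquad n^{-1/2}\sum_{|x|\le\sqrt n}|\Theta_0(\eta,\xi x+\zeta)|^2\ll H(\xi)^{-1}.\tag{14}$$

For the first, write $\eta=\ell/q+\beta$ and $z=1/n-2i\beta$. Normalized Gauss sums modulo $q$ have modulus at most $\sqrt{2/q}$. Poisson summation therefore gives
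$$|\Theta(\eta,\zeta)|\le\sqrt{2/q}\;|nz|^{-1/2}\sum_{m\in\mathbb Z}e^{-\pi\operatorname{Re}(1/z)(\zeta-m/q)^2}.$$
The sum is bounded because $\operatorname{Re}(1/z)\ge q^2/5$.

For the second, write $\xi=\ell/q+\beta$. The unimodular lattice $\{(x/\sqrt n,\sqrt n(\xi x-m)):x,m\in\mathbb Z\}$ has the primitive vector $(q/\sqrt n,\,q\beta\sqrt n)$, of length $\asymp H(\xi)/\sqrt n\le2$. So a region of bounded diameter contains $O(\sqrt n/H(\xi))$ lattice points. Thus every arc of length $n^{-1/2}$ contains $O(\sqrt n/H(\xi))$ of the points $\xi x$ with $|x|\le\sqrt n$. The large sieve inequality gives the second estimate.

By Cauchy–Schwarz,
$$|F(\xi)|^2\le\mathbb E_{X,X'}\big|\mathbb E_Y\,e(\xi(X-X')\cdot Y)\big|.$$
Detect the condition $|Y|^2=n$ by an integral over $\eta$, noting that the Gaussian weight is constant on $\Omega$. Apply the first estimate in (14) to the last five coordinates. This gives
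$$|F(\xi)|^2\ll n\int_0^1H(\eta)^{-5/2}\;\mathbb E_{X,X'}\prod_{i\le d-5}\big|\Theta_0(\eta,\xi X_i-\xi X_i')\big|\,d\eta.$$

By the count for sums of five squares, each value of $(X_1,\dots,X_{d-5})$ has probability $O(n^{-(d-5)/2})$. For fixed $X'$, the second estimate in (14) and Cauchy–Schwarz then bound the expectation by $O(H(\xi)^{-(d-5)/2})$. Finally,
$$n\int_0^1H(\eta)^{-5/2}\,d\eta\ll\sum_q q^{-3/2}\ll1.\qquad∎$$

### Passing to the limit

Pass to a subsequence along which, for every $Q$, the law of $(X\bmod Q,\ X/\sqrt n)$ restricted to the event $X\in A_j$ converges. The limit has a density $f_Q:\Omega_Q\times S\to[0,1]$ of mean at least $\bar\alpha$.

The uniform measures on the $\Omega_Q$ are consistent, so they define a probability measure on the inverse limit. The $f_Q$ form a bounded martingale, and hence converge in $L^1$ to a function $f$. Write $f_Q(u)$ for the function $f_Q(u,\cdot)$ on $S$.

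For $g,h:S\to[0,1]$, let $I(g,h)$ be the average of $g(x)h(y)$ over uniformly random pairs with $x\cdot y=t$. It is 1-Lipschitz in each argument for the $L^1$ norm. Approximation by continuous functions shows that it depends continuously on $t$. By (4) and Fourier inversion,
$$\int_{\mathbb R}\iint g(x)h(y)\,e\big(\lambda(x\cdot y-t)\big)\,d\sigma(x)\,d\sigma(y)\,d\lambda=c_t\,I(g,h),\tag{15}$$
where $c_t>0$ is the density of $x\cdot y$ at $t$.

Since $A_j$ avoids the inner product $k$,
$$n\int_0^1F(\xi)e(-k\xi)\,d\xi=0.$$
On each arc substitute $\xi=\ell/q+\lambda/n$. Fix $Q=m!$. By Lemma 10, the arcs with $q\nmid Q$ contribute $O(\sum_{q>m}q^{-2})=O(1/m)$.

On the arcs with $q\mid Q$, Lemma 10 permits dominated convergence as $j\to\infty$. By (15) and $k\equiv1\pmod Q$, the contribution of the arc about $\ell/q$ tends to
$$c_t\,\mathbb E_{u,v\in\Omega_Q}\,e\big(\ell(u\cdot v-1)/q\big)\,I(f_Q(u),f_Q(v)).$$
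Summing over these fractions, we conclude that
$$Q\;\mathbb E_{u,v\in\Omega_Q}\,1[u\cdot v\equiv1\bmod Q]\;I(f_Q(u),f_Q(v))\longrightarrow0\qquad(Q\to\infty).\tag{16}$$

### Removing the congruence condition

Let $\mathcal E_Q$ be the set of pairs $(u,w)\in\Omega_Q\times(\mathbb Z/Q)^d$ with
$$u\cdot w\equiv0\pmod Q,\qquad|w|^2\equiv0\pmod{2Q}.$$
For such a pair, $v=u+w$ lies in $\Omega_Q$ and satisfies $u\cdot v\equiv1\pmod Q$.

For fixed $u$, the number of admissible $w$ is
$$\tfrac12Q^{d-2}\sum_{\eta\in\frac1{2Q}\mathbb Z/\mathbb Z}\ \sum_{\zeta\in\frac1Q\mathbb Z/\mathbb Z}\mathbb E_w\,e(\eta|w|^2+\zeta\,u\cdot w).$$
Suppose $\eta$ has denominator $q$. Shifting the coordinates of $w$ by $q$ shows that the expectation vanishes unless $q\zeta u\in\mathbb Z^d$. Since $|u|^2\equiv1\pmod Q$, this forces $q\zeta\in\mathbb Z$.

The terms with $q=1$ contribute 1 to the double sum. There are two terms with $q=2$ to consider, each equal to 0 or 1. By the Gauss sum bound, the remaining terms total at most $\sum_{q\ge3}q^2(2/q)^{d/2}<1/2$ in absolute value. So the number of admissible $w$ lies between $Q^{d-2}/4$ and $2Q^{d-2}$.

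The same computation without $\zeta$ gives $|\Omega_Q|\le Q^{d-1}$. Therefore $|\mathcal E_Q|\ge|\Omega_Q|^2/(4Q)$, and (16) implies
$$\mathbb E_{(u,w)\in\mathcal E_Q}\,I\big(f_Q(u),f_Q(u+w)\big)\to0.$$

Fix $Q_0$. The map $(u,w)\mapsto(u,Q_0w)$ sends $\mathcal E_Q$ into itself and is at most $Q_0^d$-to-one. Since $I\ge0$, we also have
$$\mathbb E_{(u,w)\in\mathcal E_Q}\,I\big(f_Q(u),f_Q(u+Q_0w)\big)\to0.$$

The map $(u,w)\mapsto(u+Q_0w,w)$ permutes $\mathcal E_Q$. Thus $u$ and $u+Q_0w$ have the same distribution, which is within a factor 8 of uniform. They are also congruent modulo $Q_0$. Replacing $f_Q$ by $f_{Q_0}$ in both arguments and letting $Q\to\infty$, we get
$$\tfrac18\,\mathbb E_u\,I\big(f_{Q_0}(u),f_{Q_0}(u)\big)\le16\,\|f-f_{Q_0}\|_1.$$
Now let $Q_0\to\infty$. Then $I(f(u),f(u))=0$ for almost every $u$. Choose such a $u$ with $\int f(u)\,d\sigma\ge\bar\alpha$. The set $E=\{f(u)>0\}$ satisfies $\sigma(E)\ge\bar\alpha$ and $I(1_E,1_E)=0$.

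As in [DP], the density points of $E$ avoid the angle $\theta$. Indeed, suppose two of them were at angle $\theta$. A random rotation from a sufficiently small ball about the identity would send each of them into $E$ with probability greater than $1/2$. This would give $I(1_E,1_E)>0$. By the Lebesgue density theorem, $\alpha_d(\theta)\ge\sigma(E)\ge\bar\alpha$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** For any $\theta$, a finite subgraph of the angle-$\theta$ graph on $S^{d-1}$ rescales to a unit-distance graph in $\mathbb R^d$. Averaging over translations shows that its independence ratio is at least $m_1(\mathbb R^d)$. Hence both $\chi(\mathbb R^d)$ and $1/m_1(\mathbb R^d)$ are at least $1/\bar\alpha_d(\theta)$, which for large $d$ is at least $1/\alpha_{d-1}(\theta)$ by Theorem 4.

Apply Theorem 3(b) with $\theta$ small and fixed, and use $M_{d-1}(\varphi)\le M_d(\varphi)$. As $\theta\to0$ we have $G(a,y)\to1+y$, which gives the general bound. Taking $\varphi=\pi/3$ gives $(3-o(1))^d/\tau_d$.

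The Kabatiansky–Levenshtein bound [KL] states that, for $0<\varphi<\pi/2$,
$$\limsup_{d\to\infty}\frac1d\log M_d(\varphi)\le(1+u)\log(1+u)-u\log u,\qquad u=\frac{1-\sin\varphi}{2\sin\varphi}.$$
Take $\sin(\varphi/2)=2/3$. Then $\sin\varphi=4\sqrt5/9$ and $u=0.003115\ldots$, so the right side is less than $0.0212$. Finally, $\frac52e^{-0.0212}>2.447$. ∎

**Proof of Theorem 2.** An open cap of radius $\theta/2$ avoids the angle $\theta$, so Theorem 3(a) gives the formula for $\alpha_d(\theta)$. With $\sin(\theta/2)=1/(2R)$, the condition $\cos\theta\le1/3$ becomes $R\le\sqrt3/2$. Theorem 4 then gives $\chi(S_R^{d-1})\ge(2R-o(1))^d$, which matches the covering bound [Ro]. ∎

**Proof of the Corollary.** By Theorems 3(a) and 4, there is a finite subset of $S^{d-1}$ whose orthogonality graph needs $(\sqrt2-o(1))^d$ colours. Following Kahn and Kalai [KK], apply the map $x\mapsto xx^T$ into dimension $d(d+1)/2$. Squared distances become $2-2(x\cdot y)^2$, so orthogonal pairs realize the diameter. Take $d=\lfloor\sqrt{2D}\rfloor-1$. ∎

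**Remark on large spheres.** Let $R>\sqrt3/2$ and $t=1-1/(2R^2)$. Theorems 3(b) and 4, with $\varphi=\pi/2$ and $M_d(\pi/2)=2d$, give
$$\chi(S_R^{d-1})\ge\big(\sqrt t+\sqrt{1+t}-o(1)\big)^d.$$
The choice $x=1/2$ in (13) is also admissible, and corresponds to $\cos\varphi=(3t-1)/4$. Hence the upper bound (2) has the right base whenever $M_d(\varphi)=(\sin\varphi+o(1))^{-d}$ at that one angle.

## References

[AKKR] A. Akhiiarov, M. Koshelev, A. Kupavskii, A. Raigorodskii, *A polynomial method over formal power series*, arXiv:2610.39460.

[BVR] A. I. Bikeev, V. A. Voronov, A. M. Raigorodskii, *An improved upper bound on the chromatic number of the n-dimensional sphere*, arXiv:2610.32408.

[D1] J. Davies, *Measurable obstructions for unmeasurable colourings*, arXiv:2610.12301.

[D2] J. Davies, *Colouring Euclidean spaces*, arXiv:2612.00608.

[DP] E. DeCorte, O. Pikhurko, *Spherical sets avoiding a prescribed set of angles*, IMRN (2016), 6095–6117.

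[E] R. Eldan, *Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation*, Probab. Theory Related Fields 176 (2020).

[FR] P. Frankl, V. Rödl, *Forbidden intersections*, Trans. Amer. Math. Soc. 300 (1987).

[FW] P. Frankl, R. M. Wilson, *Intersection theorems with geometric consequences*, Combinatorica 1 (1981).

[I] A. Ibiapina, C. A. Gomes, A. Pio, S. Belo, E. Ferreira, *An orthogonality inequality in $\mathbb{RP}^{n-1}$ and the double-cap conjecture*, arXiv:2610.27523.

[KK] J. Kahn, G. Kalai, *A counterexample to Borsuk's conjecture*, Bull. Amer. Math. Soc. 29 (1993).

[KL] G. A. Kabatiansky, V. I. Levenshtein, *On bounds for packings on a sphere and in space*, Problems Inform. Transmission 14 (1978), 1–17.

[KMOR] T. Keleti, M. Matolcsi, F. M. de Oliveira Filho, I. Z. Ruzsa, *Better bounds for planar sets avoiding unit distances*, Discrete Comput. Geom. 55 (2016).

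[LR] D. G. Larman, C. A. Rogers, *The realization of distances within sets in Euclidean space*, Mathematika 19 (1972).

[Mag] Á. Magyar, *On distance sets of large sets of integer points*, Israel J. Math. 164 (2008).

[Mal] A. V. Malyshev, *On the representation of integers by positive quadratic forms*, Trudy Mat. Inst. Steklov 65 (1962).

[Ra] A. M. Raigorodskii, *On the chromatic number of a space*, Russian Math. Surveys 55 (2000).

[Ro] C. A. Rogers, *Covering a sphere with spheres*, Mathematika 10 (1963).
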